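\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs,microtype}
\usepackage{hyperref}
\usepackage[capitalise,nameinlink]{cleveref}
\crefname{subsection}{Subsection}{Subsections}

\swapnumbers
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{defn}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{rmk}[theorem]{Remark}

\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\frakm}{\mathfrak{m}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\ddiv}{\operatorname{div}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\CT}{\operatorname{CT}}
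\newcommand{\tqed}{\hfill$\triangleleft$}

\begin{document}

\title{The asymptotic Gr\"unbaum--Hadwiger--Ramos problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the least dimension in which any $j$ masses can be equipartitioned by $k$ hyperplanes is asymptotic to $(2^k-1)j/k$ for each fixed $k$, and is within an absolute constant factor of this for all $j$ and $k$.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{mass} on $\bbR^d$ is a Borel probability measure which vanishes on every affine hyperplane, and $k$ affine hyperplanes \emph{equipartition} a mass if each of the $2^k$ orthants they cut out has measure $2^{-k}$. The Gr\"unbaum--Hadwiger--Ramos problem asks for the numbers
\[
\Delta(j,k)=\min\{d:\text{any $j$ masses on $\bbR^d$ have a common equipartition by $k$ hyperplanes}\}.
\]
The ham sandwich theorem says that $\Delta(j,1)=j$.

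The question was raised for a single mass by Gr\"unbaum \cite{Gru60}, and Hadwiger \cite{Had66} proved that $\Delta(2,2)=\Delta(1,3)=3$. By placing masses along the moment curve, Avis \cite{Avi84} for $j=1$ and Ramos \cite{Ram96} in general showed that
\begin{equation}\label{eq:lower}
\Delta(j,k)\geq \frac{2^k-1}{k}\,j,
\end{equation}
and Ramos conjectured that $\Delta(j,k)$ is the least integer allowed by this inequality. The best general upper bound we know of is due to Mani-Levitska, Vre\'cica, and \v{Z}ivaljevi\'c \cite{MVZ06}:
\begin{equation}\label{eq:upper}
\Delta(2^t+r,k)\leq 2^{t+k-1}+r\qquad\text{for }0\leq r<2^t.
\end{equation}
The conjectured value is known to be correct when $k=2$ and $j$ is within $1$ of a power of $2$, and for $(j,k)=(2,3)$ and $(4,3)$; see the work of Blagojevi\'c, Frick, Haase, and Ziegler \cite{BFHZ16,BFHZ18}, which also identifies gaps in several other claimed cases. In general \eqref{eq:upper} exceeds \eqref{eq:lower} by a factor of at least $k/4$. To our knowledge no upper bound of smaller order than $2^kj$ was known, even for $j=1$.

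The bound \eqref{eq:upper} comes from an Euler class in mod $2$ cohomology, which is the $j$th power of the polynomial
\[
f=\prod_{\emptyset\neq S\subset\{1,\dots,k\}}\ell_S,\qquad \ell_S=\sum_{i\in S}x_i.
\]
To approach \eqref{eq:lower} one needs a monomial of $f^j$ whose exponents are all about equal. There are many of these over $\bbZ$, but their coefficients tend to be even. We recover them using chromatic equivariant homotopy theory.

Balderrama's computation of the $C_2$-equivariant $K(1)$-local sphere \cite{Bal21} is built on Borel $K$-theory, whose coefficients are governed by the relation $\rho\cdot h=0$. Here $\rho$ is the Euler class of the sign representation and $h=2-\rho^2\tau^{-2}\beta$ is the transfer. Modulo the transfer, the Euler class of the complex sign representation is therefore equal to $2$, and divisibility by Euler classes turns into a question about powers of $2$. This is how the Mahowald invariants of powers of $2$ appear in that work. The same phenomenon occurs for $C_2^k$ at height $k$, with the sign representation replaced by the reduced regular representation. This is exactly the representation that controls equipartitions, and it leads to the following.

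\begin{theorem}\label{thm:main}
The lower bound \eqref{eq:lower} is sharp in the following two senses.
\begin{enumerate}
\item For each fixed $k$, we have $\displaystyle\Delta(j,k)=\frac{2^k-1}{k}\,j+O_k\bigl(j^{k/(k+1)}\bigr)$.
\item For all $j,k\geq 1$, we have $\displaystyle\Delta(j,k)\leq 65\cdot\frac{2^k}{k}\,j$.\tqed
\end{enumerate}
\end{theorem}

\begin{rmk}
For Gr\"unbaum's original question, part (2) gives $\Delta(1,k)=\Theta(2^k/k)$. Equivalently, the largest $k$ such that every mass on $\bbR^d$ can be equipartitioned by $k$ hyperplanes is $\log_2d+\log_2\log_2d+O(1)$.
\tqed
\end{rmk}

\begin{rmk}
Part (1) is the asymptotic form of Ramos's conjecture. We do not obtain the exact value of $\Delta(j,k)$ in any new case. The constant implicit in (1) is not computed, and the constant $65$ is not optimized.
\tqed
\end{rmk}

\begin{rmk}
Euler classes in generalized cohomology have long been used in theorems of Borsuk--Ulam type; see \cite{Cra22} and its references for $K$-theory and cyclic groups. When $k=2$, the obstruction we use is a close relative of the one behind Davis's nonimmersion theorem for real projective spaces \cite{Dav84}. Our estimate for the central coefficients of $f^N$ is a $2$-adic analogue of the theorem of Duistermaat and van der Kallen on constant terms of powers of a Laurent polynomial \cite{DK98}. Its proof borrows the comparison of twisted logarithmic de Rham complexes from the theory of vanishing theorems \cite{EV92}, and the uniform Serre vanishing it uses is in the spirit of Tanaka's \cite{Tan22}.
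\tqed
\end{rmk}

Let $G=\{\pm1\}^k\subset\bbT=(S^1)^k$, write $L_1,\dots,L_k$ for the standard complex characters of $\bbT$, and set $L_S=\bigotimes_{i\in S}L_i$. The geometry enters only through the following standard test map, as in \cite{Ram96,MVZ06}.

\begin{lemma}\label{lem:test}
If $\Delta(j,k)>2m-1$ and $j\leq 2n$, then there is a nowhere vanishing $G$-map
\[
Y_m=S(mL_1)\times\cdots\times S(mL_k)\rightarrow\bigoplus_{S\neq\emptyset}nL_S.
\]
\end{lemma}
\begin{proof}
Choose $j$ masses on $\bbR^{2m-1}$ with no common equipartition. For each of these masses $\mu$ and each $S\neq\emptyset$, consider the function
\[
(u_1,\dots,u_k)\mapsto\int\prod_{i\in S}\operatorname{sign}\langle u_i,(p,1)\rangle\,d\mu(p)
\]
on $(S^{2m-1})^k$. It is continuous by dominated convergence, and transforms under $G$ by the real character underlying $L_S$. At a common zero of all these functions, each $u_i$ defines a genuine hyperplane and all $2^k$ sign patterns are equally likely for each $\mu$. So there is no common zero.
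\end{proof}

Morava $E$-theory converts this into a purely algebraic criterion, \cref{prop:criterion}: it suffices to find a nearly central coefficient of $f^N$ which is not too divisible by $2$. We produce such coefficients in two ways. An integral form of the hard Lefschetz theorem gives explicit bounds but loses a constant factor, and proves (2). The de Rham--Witt complex of a compactification of the complement of $f=0$ over $\bbF_2$ gives the sharp slope, and proves (1).

\subsection{Conventions and notation}

\subsubsection{The integer $q$}
We write $q=2^k-1$ for the degree of $f$. Implied constants in $O_k(-)$ depend only on $k$.

\subsubsection{Ideals}
We abbreviate $(x_1^m,\dots,x_k^m)$ to $(x^m)$. Thus $f^N\notin(2^\nu,x^m)$ means that some monomial with all exponents less than $m$ appears in $f^N$ with coefficient not divisible by $2^\nu$.

\subsubsection{Quotients}
If $R$ is an $E_\infty$ ring and $a\in\pi_0R$, then $R/a$ is the cofiber of multiplication by $a$, and $R/(a_1,\dots,a_r)$ is the tensor product over $R$ of the modules $R/a_i$.

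\section{Morava \texorpdfstring{$E$}{E}-theory}

This section reduces the equipartition problem to arithmetic. In \cref{ssec:level} we evaluate the Euler class of \cref{lem:test} in a ring where it is a power of $2$. In \cref{ssec:criterion} we translate the result into a statement about the integer polynomial $f$.

\subsection{Level structures}\label{ssec:level}

Let $E$ be the Morava $E$-theory of a formal group of height $k$ over $\bbF_2$. This is an even-periodic $E_\infty$ ring \cite{GH04}, and $E_0$ is a complete regular local ring of dimension $k$. Fix a coordinate on its formal group, and set $R=F(B\bbT_+,E)$. Then
\[
\pi_0R=E_0[[x_1,\dots,x_k]],
\]
and the Euler class $x_S$ of $L_S$ is the formal sum of the $x_i$ for $i\in S$.

Let $D$ be the ring classifying full level $2$ structures on the formal group of $E$. We need the following facts, due to Drinfeld \cite[Proposition 4.3]{Dri74}. The ring $D$ is a quotient of $\pi_0R$ in which $[2](x_i)=0$. It is a regular local ring of dimension $k$, with residue field $\bbF_2$ and maximal ideal $\frakm=(x_1,\dots,x_k)$. In $D[[z]]$, the series $[2](z)$ is a unit multiple of $z\prod_{S\neq\emptyset}(z-x_S)$.

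\begin{lemma}\label{lem:two}
The Euler class $e=\prod_{S\neq\emptyset}x_S$ is a unit multiple of $2$ in $D$. Moreover
\[
D\cong\bbZ_2[[x_1,\dots,x_k]]/(2-g)
\]
for some power series $g$ which agrees with $f$ in degrees $\leq q$.
\end{lemma}
\begin{proof}
The first claim follows by comparing coefficients of $z$ in the factorization of $[2](z)$. As $x_S\equiv\ell_S\pmod{\frakm^2}$ and every unit of $D$ is $1$ modulo $\frakm$, we get $2\equiv f\pmod{\frakm^{q+1}}$. The map $\bbZ_2[[x_1,\dots,x_k]]\rightarrow D$ is surjective, so $2=g$ in $D$ for some $g$ of the stated form. The quotient of $\bbZ_2[[x_1,\dots,x_k]]$ by $2-g$ is regular of dimension $k$, and in particular a domain. Its surjection onto the $k$-dimensional ring $D$ is therefore an isomorphism.
\end{proof}

When $k=1$, the ring $D$ is the quotient of $E^0BC_2$ by the transfer, and this is the relation from \cite{Bal21} recalled in the introduction.

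\begin{prop}\label{prop:euler}
If $\Delta(j,k)>2m-1$ and $j\leq2n$, then $2^n\in(x^m)D$.
\end{prop}
\begin{proof}
By \cref{lem:test}, $e^n$ maps to zero in $E^0(Y_m/G)$. We have $Y_m/G=(Y_m\times\bbT/G)/\bbT$ and $\bbT/G=\prod_iS(L_i^{\otimes2})$. The Gysin sequences of these $2k$ spheres give an equivalence
\[
F((Y_m/G)_+,E)\simeq R/([2](x_1),\dots,[2](x_k))\otimes_RR/(x^m)
\]
of $R$-modules under $R$.

As $\pi_0R$ and $D$ are regular local rings, the kernel of $\pi_0R\rightarrow D$ is generated by a regular sequence. Let $M$ be the quotient of $R$ by this sequence, so that $\pi_\ast M$ is even with $\pi_0M=D$. The quotient of an even $E_\infty$ ring by a non-zero-divisor admits a unital multiplication in the homotopy category of modules \cite[Proposition 3.1]{Str99}, and hence so does $M$.

Each $[2](x_i)$ vanishes in $D$, so the unit $R\rightarrow M$ extends over $R/[2](x_i)$. Multiplying these extensions together gives a map
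\[
F((Y_m/G)_+,E)\rightarrow M\otimes_RR/(x^m)
\]
under $R$. The sequence $x_1^m,\dots,x_k^m$ is regular in $D$, so $\pi_0$ of the target is $D/(x^m)$. Thus $e^n\in(x^m)D$, and \cref{lem:two} finishes the proof.
\end{proof}

\subsection{A criterion for equipartitions}\label{ssec:criterion}

Let $A=\bbZ_2[x_1,\dots,x_k]/(x^m)$. This is a graded ring, free over $\bbZ_2$.

\begin{lemma}\label{lem:divisible}
If $2^n\in(x^m)D$, then $f^{n+(q+1)(\nu-1)}\in2^\nu A$ for all $\nu\geq1$.
\end{lemma}
\begin{proof}
By \cref{lem:two}, $g^n$ is divisible by $2-g$ in $A$. As $g$ is nilpotent in $A$, we may expand $(2-g)^{-1}$ in $A\otimes\bbQ$ to find that
\[
\sum_{i\geq0}2^{-i-1}g^{N+i}\in A\qquad\text{for all }N\geq n.
\]
Write $n_\nu=n+(q+1)(\nu-1)$ and induct on $\nu$. Take $N=n+q(\nu-1)$, and consider the component of this sum in degree $qn_\nu=q(N+\nu-1)$.

The terms with $i\geq\nu$ do not contribute, and the term with $i=\nu-1$ contributes $2^{-\nu}f^{n_\nu}$. Suppose $i<\nu-1$. The relevant component of $g^{N+i}$ lies $q(\nu-1-i)$ degrees above its lowest one. Expanding $(f+(g-f))^{N+i}$, each factor of $g-f$ uses up at least one of these degrees. So this component is a multiple of
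\[
f^{N+i-q(\nu-1-i)}=f^{n_{i+1}},
\]
which lies in $2^{i+1}A$ by induction. These terms thus contribute elements of $A$, and it follows that $2^{-\nu}f^{n_\nu}\in A$.
\end{proof}

\begin{prop}\label{prop:criterion}
Let $j,m,\nu,N$ be positive integers with $N\geq j/2+2^k\nu$. If $f^N\notin(2^\nu,x^m)$, then $\Delta(j,k)\leq2m-1$.
\end{prop}
\begin{proof}
Apply \cref{prop:euler} and \cref{lem:divisible} with $n=\lceil j/2\rceil$, noting that $n+(q+1)(\nu-1)\leq N$.
\end{proof}

\section{Some preliminaries}

We now prepare the two methods for estimating the coefficients of $f^N$. \cref{ssec:lefschetz} is elementary, and is all that is needed for \cref{thm:main}(2). The other two subsections are used for \cref{thm:main}(1), and assume $k\geq2$.

\subsection{Lefschetz operators}\label{ssec:lefschetz}

Over $\bbQ$, the following injectivity statement is the hard Lefschetz theorem for a product of projective spaces, as in \cite{Sta80}. To control denominators we use the formula for the simple reflection in terms of divided powers, as in \cite[Chapter 5]{Lus93}.

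\begin{lemma}\label{lem:lefschetz}
Fix $s,m\geq1$, and set
\[
A=\bbZ_{(2)}[x_1,\dots,x_s]/(x_1^{m+1},\dots,x_s^{m+1}),\quad\ell=x_1+\cdots+x_s,\quad c=\lfloor s\log_2(sm)\rfloor.
\]
Let $P\in A$ be homogeneous of degree $\delta$, and suppose $2\delta+N\leq sm$. If $\ell^NP\in2^{\nu+c}A$, then $P\in2^\nu A$.
\end{lemma}
\begin{proof}
The irreducible representation of $\mathfrak{sl}_2$ of highest weight $w$ has a basis $z_0,\dots,z_w$, on which the divided powers of the raising operator $\ell$ and the lowering operator $\lambda$ act by
\[
\ell^{(r)}z_a=\binom{a+r}{r}z_{a+r},\qquad\lambda^{(r)}z_a=\binom{w-a+r}{r}z_{a-r}.
\]
Taking $w=m$ and $z_a=x_i^a/a!$ identifies $A\otimes\bbQ$ with a tensor product of $s$ such representations, in which the raising operator is multiplication by $\ell$. The $\bbZ_{(2)}$-lattice $M$ spanned by the elements $\prod_ix_i^{a_i}/a_i!$ is stable under all $\ell^{(r)}$ and $\lambda^{(r)}$. Elements of degree $\delta$ have weight $-\mu$, where $\mu=sm-2\delta\geq N$.

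Consider the operators
\[
\Theta=\sum_{b\geq0}(-1)^b\lambda^{(b)}\ell^{(\mu+b)},\qquad\Theta'=\sum_{b\geq0}(-1)^b\ell^{(b)}\lambda^{(\mu+b)}.
\]
If $z_a$ has weight $-\mu$ in an irreducible representation, so that $w-2a=\mu$, then
\[
\Theta z_a=\sum_{b=0}^a(-1)^b\binom{a}{b}\binom{w-a+b}{a}z_{w-a}=(-1)^az_{w-a}.
\]
Symmetrically $\Theta'z_{w-a}=(-1)^az_a$. By complete reducibility, $P=\Theta'\Theta P$.

A binomial coefficient $\binom{u}{v}$ has $2$-adic valuation at most $\log_2u$. So a multinomial coefficient with $s$ parts and total at most $sm$ has valuation at most $c$. In each degree $u$, it follows that
\[
u!\,M_u\subset A_u\subset2^{-c}u!\,M_u.
\]
For $r\geq\mu$ we have $\ell^rP\in2^{\nu+c}A$, and hence
\[
\ell^{(r)}P\in2^\nu\frac{(\delta+r)!}{r!}M\subset2^\nu\delta!\,M.
\]
Therefore $P=\Theta'\Theta P\in2^\nu\delta!\,M_\delta\subset2^\nu A$.
\end{proof}

\subsection{A compactification}\label{ssec:compact}

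Consider $\mathbb{P}^{k-1}$ over $\bbF_2$, with homogeneous coordinates $x_1,\dots,x_k$. Let $T$ be the torus on which $x_1\cdots x_k\neq0$, and let $X^\circ\subset T$ be the affine open on which $f\neq0$. Thus $X^\circ$ is the complement of all the $\bbF_2$-rational hyperplanes.

Let $X$ be obtained from $\mathbb{P}^{k-1}$ by blowing up the rational points, then the strict transforms of the rational lines, and so on. This is a wonderful model in the sense of De Concini--Procesi \cite{DP95}; see also \cite[Section 4]{Ito05}. It is smooth and projective, and $\partial X=X\setminus X^\circ$ is a simple normal crossings divisor. Its components $X_W$ are indexed by the nonzero proper subspaces $W$ of the space of linear forms over $\bbF_2$.

The standard charts on $X$ are as follows. Given a basis $y_1,\dots,y_k$ of the linear forms, put $W_r=\langle y_1,\dots,y_r\rangle$, and put $t_r=y_r/y_{r+1}$ for $r<k$. A linear form $\ell\in W_p\setminus W_{p-1}$ satisfies
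\begin{equation}\label{eq:chart}
\ell/y_p=1+c_{p-1}t_{p-1}+c_{p-2}t_{p-2}t_{p-1}+\cdots+c_1t_1\cdots t_{p-1}
\end{equation}
for some $c_i\in\bbF_2$. Let $\gamma$ be the product of these polynomials over all $\ell\neq 0$, so that $\gamma(0)=1$. Then $\Spec\bbF_2[t_1,\dots,t_{k-1}][\gamma^{-1}]$ is an open subset of $X$ containing $X^\circ$, and it meets $\partial X$ in the divisors $X_{W_r}=\{t_r=0\}$. These charts cover $X$.

Call $W$ a \emph{coordinate subspace} if it is spanned by some of the $x_i$. We will study the powers of
\[
\varphi=\frac{f^k}{(x_1\cdots x_k)^q},
\]
whose reduction mod $2$ is regular on $T$ and invertible on $X^\circ$.

\begin{lemma}\label{lem:order}
The order of $\varphi$ along $X_W$ is $k(|W|-1)-q\cdot|\{i:x_i\in W\}|$. This is negative if $W$ is a coordinate subspace, and is $k$ if $W$ is any other line.
\end{lemma}
\begin{proof}
By \eqref{eq:chart}, $\ell/y_k$ has order $1$ along $X_{W_r}$ if $\ell\in W_r$, and order $0$ otherwise. This gives the formula. For a coordinate subspace of dimension $w<k$ the order is $k(2^w-1)-w(2^k-1)$, which is negative as $(2^w-1)/w$ is strictly increasing.
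\end{proof}

\subsection{The de Rham--Witt complex}\label{ssec:witt}

Fix $\nu\geq1$. We write $W_\nu\Omega^\bullet$ for the de Rham--Witt complex, $V$ for its Verschiebung, and $[u]$ for the Teichm\"uller representative of $u$.

We recall the explicit description of this complex for a Laurent polynomial ring from \cite[I.2]{Ill79}. The differential graded algebra $W_\nu\Omega^\bullet_{\bbF_2[t^{\pm1}]}$ is a direct sum of subcomplexes $\calE_a$, indexed by \emph{weights} $a\in2^{1-\nu}\bbZ^{k-1}$. Weights add under multiplication and are halved by $V$. Let $\Lambda$ be the exterior algebra over $\bbZ_{(2)}$ on the forms $\dlog t_r$, and identify $a$ with $\sum_ra_r\dlog t_r$. If $a$ has denominator exactly $2^p$, then
\[
\calE_a=t^a\,(2^p\Lambda+2^pa\wedge\Lambda)\otimes\bbZ/2^{\nu-p},
\]
with differential $a\wedge(-)$. We will use the following properties.
\begin{enumerate}
\item[(a)] $\calE_a$ is spanned by the forms $V^p([t^{2^pa}]\dlog[t_{r_1}]\cdots\dlog[t_{r_i}])$ and their differentials.
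\item[(b)] If $a$ is not integral, then $\calE_a$ is acyclic. If $a$ is integral, then $\calE_a$ is a Koszul complex, and its cohomology is killed by each $a_r$.
\item[(c)] $W_\nu(\bbF_2[t^{\pm1}])$ is a graded subring of $(\bbZ/2^\nu)[t^{\pm1/2^\infty}]$. If $u\in\bbZ[t^{\pm1}]$, then the Teichm\"uller representative of its reduction is $u(t^{1/2^s})^{2^s}$ for any $s\geq\nu-1$.
\item[(d)] Forms on $\bbF_2[t]$ have only nonnegative weights. A form whose weights all have $a_r>0$ extends over $t_r=0$.
\item[(e)] Inverting a function $u$ has the effect of inverting $[u]$ \cite[I.1.11]{Ill79}.
\end{enumerate}

We also need the structure of the restriction maps \cite[I.3.9]{Ill79}. On a smooth scheme, write $F$ for the Frobenius and $B_p^i\subset Z_p^i\subset F^p_\ast\Omega^i$ for the iterated boundaries and cycles defined by the Cartier operator. The kernel of the surjection $W_{p+1}\Omega^i\rightarrow W_p\Omega^i$ sits in an exact sequence
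\begin{equation}\label{eq:graded}
0\rightarrow F^p_\ast\Omega^i/B^i_p\rightarrow\ker(W_{p+1}\Omega^i\rightarrow W_p\Omega^i)\rightarrow F^p_\ast\Omega^{i-1}/Z^{i-1}_p\rightarrow0,
\end{equation}
induced by $V^p$ and $dV^p$. The outer terms are locally free.

\begin{defn}
Let $L=\sum_WL_WX_W$ with $L_W\in\bbZ[\frac12]$. Define $\calW^\bullet(L)$ to be the subcomplex of the direct image on $X$ of $W_\nu\Omega^\bullet_{X^\circ}$ which is additively generated by the local sections
\[
V^p([v]\dlog[u_1]\cdots\dlog[u_i])
\]
and their differentials. Here $0\leq p<\nu$, the $u_1,\dots,u_i$ are invertible away from $\partial X$, and $v$ is regular away from $\partial X$ with order at least $-2^pL_W$ along each $X_W$.
\tqed
\end{defn}

\begin{lemma}\label{lem:local}
On a standard chart, $\calW^\bullet(L)$ is the quasi-coherent sheaf associated to
\[
\Bigl(\bigoplus_{a_r\geq-L_{W_r}\text{ for all }r}\calE_a\Bigr)\bigl[[\gamma]^{-1}\bigr].
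\]
\end{lemma}
\begin{proof}
Locally on the chart, each $u_i$ is a monomial times a unit, and $v$ is a regular function times a monomial $t^b$ with $b_r\geq-2^pL_{W_r}$. By (d) and (e), and as $V$ halves weights, the generators of $\calW^\bullet(L)$ lie in the stated sheaf.

Conversely, (a) shows that each $\calE_a$ in the sum lies in $\calW^\bullet(L)$. It remains to see that $\calW^\bullet(L)$ is stable under multiplication by $[u]$ for a local unit $u$. This follows from the identities
\[
[u]V^p\omega=V^p([u]^{2^p}\omega),\qquad[u]\,dV^p\omega=d([u]V^p\omega)-V^p([u]^{2^p}\dlog[u]\,\omega).\qedhere
\]
\end{proof}

In particular, if $L$ is integral, then $\calW^i(L)$ is obtained from $\calW^i(0)$ by twisting with the Teichm\"uller lift of the line bundle $\calO(L)$. Multiplication by $[\varphi]$ is an isomorphism of sheaves $\calW^i(L)\cong\calW^i(L-\ddiv\varphi)$, though it does not commute with $d$.

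\begin{lemma}\label{lem:serre}
There is an integral divisor $H$ supported on $\partial X$, independent of $\nu$, such that all the sheaves $\calW^i(H)$ have vanishing higher cohomology.
\end{lemma}
\begin{proof}
For a Laurent polynomial ring, the sequence \eqref{eq:graded} is graded by weight. Taking the part of nonnegative weight in each chart and localizing, we obtain the same sequence for $\calW^i(0)$, with $\Omega^i$ replaced by $\Omega^i_X(\log\partial X)$. For the rest of the proof, $\Omega^i$, $B_p^i$, and $Z_p^i$ refer to logarithmic forms.

The logarithmic Cartier isomorphism \cite[Theorem 7.2]{Kat70} gives $Z^i_p/B^i_p\cong\Omega^i$ and $F_\ast Z^i_s/Z^i_{s+1}\cong B_1^{i+1}$. So the outer terms of \eqref{eq:graded} have finite filtrations with quotients of the form $\Omega^i$ or $F^s_\ast B_1^i$. By the projection formula, $\calW^i(H)$ has a finite filtration with quotients of the form
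\[
\Omega^{i'}\otimes\calO(H)\qquad\text{or}\qquad F^s_\ast\bigl(B_1^{i'}\otimes\calO(2^sH)\bigr).
\]
There are only finitely many sheaves $\Omega^{i'}$ and $B_1^{i'}$. By Serre vanishing, there is an ample $H$ such that their twists by every positive multiple of $H$ have no higher cohomology. As $X^\circ$ has trivial Picard group, we may take $H$ to be supported on $\partial X$.
\end{proof}

The next lemma says that, up to a small power of $2$, a high order of vanishing along the boundary costs nothing in cohomology.

\begin{lemma}\label{lem:poincare}
Let $L$ be an integral divisor with $|L_W|<2^{\tau+1}$ for all $W$. Let $L'$ be obtained from $L$ by replacing each negative coefficient with $-2^{-\nu}$. Then the cokernel of
\[
\bbH^{k-1}(X;\calW^\bullet(L))\rightarrow\bbH^{k-1}(X;\calW^\bullet(L'))
\]
is killed by $2^{k\tau}$.
\end{lemma}
\begin{proof}
Let $\calQ=\calW^\bullet(L')/\calW^\bullet(L)$. By \cref{lem:local}, on a chart $\calQ$ is a localization of a sum of complexes $\calE_a$, each having $0<a_r<2^{\tau+1}$ for some $r$. By (b), the cohomology of this sum is killed by $2^\tau$. Inverting $[u]$ is the same as inverting $[u]^{2^\nu}$, and multiplication by the latter commutes with $d$. So the cohomology sheaves of $\calQ$ are also killed by $2^\tau$.

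The group $\bbH^{k-1}(X;\calQ)$ is filtered by subquotients of the $k$ groups $H^p(X;\mathcal{H}^{k-1-p}\calQ)$ for $0\leq p<k$. It is therefore killed by $2^{k\tau}$, and the lemma follows from the long exact sequence.
\end{proof}

Finally, consider the invariant top form on the torus,
\[
\theta=\dlog[x_1/x_2]\cdots\dlog[x_{k-1}/x_k].
\]

\begin{lemma}\label{lem:theta}
The form $\theta$ is a global section of $\calW^{k-1}(-2^{-\nu}\sum_WX_W)$, where the sum is over those $W$ which are not coordinate subspaces.
\end{lemma}
\begin{proof}
By definition $\theta$ is a section of $\calW^{k-1}(0)$. Fix a chart, and fix $r$ such that $W_r$ is not a coordinate subspace. We must show that $\theta$ vanishes in the quotient of $\calW^\bullet(0)$ by the ideal of forms with weights $a_r>0$. In this quotient, $\dlog[u]=\dlog[u|_{t_r=0}]$ for any unit $u$ on the chart.

Let $I=\{i:x_i\notin W_r\}$, so that $|I|>k-r$, and pick $i_0\in I$. The form $\theta$ is a multiple of the product of the forms $\dlog[x_i/x_{i_0}]$ for $i\in I\setminus\{i_0\}$. By \eqref{eq:chart}, each $x_i/x_{i_0}$ is a monomial in $t_{r+1},\dots,t_{k-1}$ times a unit whose restriction to $t_r=0$ involves only these variables. In the quotient, the product is thus a form of degree $|I|-1>k-1-r$ in $k-1-r$ variables, and so is zero.
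\end{proof}

\begin{lemma}\label{lem:ct}
There is a homomorphism $\CT\colon\Gamma(X^\circ;W_\nu\Omega^{k-1})\rightarrow\bbZ/2^\nu$ which kills exact forms, and which sends a form on $T$ to the coefficient of $\theta$ in its component of weight $0$.
\end{lemma}
\begin{proof}
Use the chart with $y_i=x_i$, in which $T=\Spec\bbF_2[t^{\pm1}]$. As $\gamma(0)=1$, the element $[\gamma]-1$ involves only nonzero nonnegative weights. So $[\gamma]$ is invertible in the differential graded algebra of formal sums of homogeneous forms with weights bounded below. This algebra therefore receives a map from $\Gamma(X^\circ;W_\nu\Omega^\bullet)$. Now project to $\calE_0$, which has zero differential and is generated by $\theta$ in top degree.
\end{proof}

\section{Central coefficients}

This section proves \cref{thm:main}. Each of its two parts is obtained by first estimating a coefficient of $f^N$, and then applying \cref{prop:criterion}.

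\subsection{The uniform bound}\label{ssec:uniform}

\begin{prop}\label{prop:uniform}
Let $N\geq1$ and $m\geq2^{k+3}N/(k+1)$. Then $f^N\notin(2^\nu,x^{m+1})$, where $\nu=1+q\lfloor k\log_2(km)\rfloor$.
\end{prop}
\begin{proof}
Let $A=\bbZ_{(2)}[x_1,\dots,x_k]/(x^{m+1})$. Starting from $1\notin2A$, we multiply by the factors $\ell_S^N$ one at a time, in order of increasing $|S|$. The number $b_s$ of nonempty subsets of size at most $s$ satisfies
\[
\frac{b_s}{s}\leq\sum_{i=1}^k\frac1i\binom{k}{i}\leq\sum_{i=1}^k\frac{2}{i+1}\binom{k}{i}\leq\frac{2^{k+2}}{k+1},
\]
so that $2Nb_s\leq sm$. When we reach a set $S$ of size $s$, the product $P$ formed so far has degree $\delta\leq N(b_s-1)$, and hence $2\delta+N\leq sm$.

Expand $P$ in terms of monomials in the variables outside $S$. Its coefficients are homogeneous of degree at most $\delta$ in the variables from $S$, and \cref{lem:lefschetz} applies to each of them. Thus $P\notin2^aA$ implies $\ell_S^NP\notin2^{a+c}A$, where $c=\lfloor k\log_2(km)\rfloor$. After $q$ steps we find $f^N\notin2^\nu A$.
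\end{proof}

This is only useful when $j$ is large compared with $2^k$. We can arrange for that with the following well-known reduction.

\begin{lemma}\label{lem:reduce}
$\Delta(j,k)\leq\Delta(2^{k-l}j,l)$ for $1\leq l\leq k$.
\end{lemma}
\begin{proof}
It is enough to treat $l=k-1$. As $\Delta(2j,k-1)\geq j$ by \eqref{eq:lower}, in this dimension we may bisect all $j$ masses by one hyperplane. Then equipartition the $2j$ halves by $k-1$ more.
\end{proof}

\begin{proof}[Proof of \cref{thm:main}(2)]
If $k<40$, then \cref{lem:reduce} with $l=1$ gives $\Delta(j,k)\leq2^{k-1}j\leq20\cdot2^kj/k$. So suppose $k\geq40$, and set
\[
l=\lfloor k/4\rfloor\geq10,\qquad J=2^{k-l}j\geq8^l,\qquad m=\lceil2^{l+3}J/(l+1)\rceil.
\]
Apply \cref{prop:uniform} in $l$ variables with $N=J$. As $lm\leq2^{l+4}J$, the resulting $\nu$ satisfies
\[
2^l\nu\leq4^ll\,(l+4+\log_2J)\leq J/2.
\]
For the last inequality it suffices to take $J=8^l$, where it reads $8l(l+1)\leq2^l$ and holds for $l\geq10$. Now \cref{lem:reduce} and \cref{prop:criterion} give
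\[
\Delta(j,k)\leq\Delta(J,l)\leq2m+1\leq\frac{2^{k+4}j}{l+1}+3\leq65\cdot\frac{2^k}{k}\,j.\qedhere
\]
\end{proof}

\subsection{The asymptotic bound}\label{ssec:asymptotic}

The Lefschetz argument stops at the middle degree of $A$, whereas \eqref{eq:lower} corresponds to the top degree. To reach the top, we modify a multiple of $\theta$ by an exact form until it becomes divisible by a high power of $[\varphi]$.

\begin{prop}\label{prop:central}
For each $k\geq2$ there is an integer $C\geq1$ with the following property. If $n\geq C$ and $s\geq k\log_2n+C$, then
\[
f^{kn2^s}\notin(2^s,x^m)\qquad\text{for }m=(qn+C)2^s+1.
\]
\end{prop}
\begin{proof}
Fix $H$ as in \cref{lem:serre}. By \cref{lem:order}, we may fix an integer $c\geq0$ such that $L^0=H-c\ddiv\varphi$ has negative coefficient at every line $W$ which is not a coordinate subspace. Let
\[
L=L^0-n\ddiv\varphi.
\]
By \cref{lem:order} again, once $n$ is large we have $L_W\geq0$ for every coordinate subspace $W$. Let $\tau=\lfloor\log_2\max_W|L_W|\rfloor$, and work with Witt vectors of length
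\[
\nu=k\tau+1\leq k\log_2n+O_k(1).
\]

Let $L'$ be as in \cref{lem:poincare}. Its negative coefficients occur only at subspaces which are not coordinate subspaces, so \cref{lem:theta} shows that $\theta$ is a global section of $\calW^{k-1}(L')$. By \cref{lem:poincare}, the class of $2^{k\tau}\theta$ lifts to $\bbH^{k-1}(X;\calW^\bullet(L))$.

Each $\calW^i(L)$ is isomorphic as a sheaf to $\calW^i(H)$, and so has no higher cohomology. The lift is therefore represented by a global section $\omega$ of $\calW^{k-1}(L)$. On the affine open $X^\circ$, the forms $\omega$ and $2^{k\tau}\theta$ differ by an exact form. By \cref{lem:ct},
\begin{equation}\label{eq:nonzero}
\CT(\omega)=2^{k\tau}\neq0\quad\text{in }\bbZ/2^\nu.
\end{equation}

Write $\omega=[\varphi]^n\eta$, so that $\eta$ is a global section of $\calW^{k-1}(L^0)$. By our choice of $c$ and property (d), $\eta$ is regular at the generic point of each rational hyperplane meeting $T$. By \eqref{eq:graded}, the sheaf $W_\nu\Omega^{k-1}_T$ is a successive extension of locally free sheaves, so its sections extend over subsets of codimension $2$. Thus $\eta$ is a form on $T$, and is a finite sum of homogeneous components.

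Index the weights of forms on $T$ by the exponents $(a_1,\dots,a_k)$ of $x_1,\dots,x_k$, which sum to zero. Consider a chart whose basis is a permutation of the $x$'s with $y_1=x_i$. In this chart the exponent of $t_1$ in $x^a$ is $a_i$. Expanding $[\gamma]^{-1}$ as in \cref{lem:ct} only introduces nonnegative weights, so \cref{lem:local} shows that every weight of $\eta$ satisfies
\[
a_i\geq-L^0_{\langle x_i\rangle}.
\]
As $L^0$ does not depend on $n$, we have $a_i\geq-C$ for all $i$ and some constant $C$.

By \eqref{eq:nonzero}, the product $[\varphi]^n\eta$ has a nonzero component of weight $0$. So $[\varphi]^n$ has a nonzero component in some weight $b$ with $b_i\leq C$ for all $i$. By (c), for any $s\geq\nu$ the coefficient of $x^{2^sb}$ in the integer Laurent polynomial
\[
\varphi^{n2^s}=\frac{f^{kn2^s}}{(x_1\cdots x_k)^{qn2^s}}
\]
is not divisible by $2^\nu$, and hence not by $2^s$. The corresponding monomial of $f^{kn2^s}$ has all exponents at most $(qn+C)2^s$. Enlarging $C$ to absorb the conditions on $n$ and $s$ completes the proof.
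\end{proof}

\begin{proof}[Proof of \cref{thm:main}(1)]
The case $k=1$ is the ham sandwich theorem, so let $k\geq2$. In view of \eqref{eq:lower}, we only need an upper bound for large $j$. With $C$ as in \cref{prop:central}, set
\[
s=\Bigl\lceil\frac{k}{k+1}\log_2j\Bigr\rceil+C,\qquad n=\Bigl\lceil\frac{j/2+2^ks}{k2^s}\Bigr\rceil.
\]
For large $j$ we have $C\leq n\leq j^{1/(k+1)}$, and so $s\geq k\log_2n+C$. Thus \cref{prop:central} applies. As $kn2^s\geq j/2+2^ks$, \cref{prop:criterion} gives
\[
\Delta(j,k)\leq2(qn+C)2^s+1\leq\frac{q}{k}\,j+O_k(2^s)=\frac{2^k-1}{k}\,j+O_k\bigl(j^{k/(k+1)}\bigr).\qedhere
\]
\end{proof}

\section{Tables}

The following compares \cref{thm:main}(1) with the bound \eqref{eq:upper}. Writing $U(j,k)$ for the right side of \eqref{eq:upper}, the ratio $U(j,k)/j$ oscillates between $(2^{k-1}+1)/2$ and $2^{k-1}$ as $j$ grows.

\begin{center}
\begin{tabular}{lccccc}
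\toprule
$k$&$2$&$3$&$4$&$5$&$6$\\
\midrule
$\limsup_jU(j,k)/j$&$2$&$4$&$8$&$16$&$32$\\
$\liminf_jU(j,k)/j$&$3/2$&$5/2$&$9/2$&$17/2$&$33/2$\\
$\lim_j\Delta(j,k)/j$&$3/2$&$7/3$&$15/4$&$31/5$&$21/2$\\
\bottomrule
\end{tabular}
\end{center}

\end{document}
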